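# Existence of Kohn–Sham potentials in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the ensemble $v$-representability problem for positive densities in three dimensions, for any number of fermions, with or without Coulomb repulsion. A density $\rho$ of finite kinetic energy that is locally bounded above and below comes from a ground-state ensemble of a potential in $L^p_{\rm loc}$, $p\ge 3/2$, if and only if $\Delta\sqrt\rho\in L^p_{\rm loc}$. On a connected domain the potential is unique up to a constant. Consequently every atomic or molecular ground state has an exact exchange-correlation potential, continuous on $\{\rho>0\}$. On the torus we also prove exact representability at every excited level and continuous differentiability of Lieb's functional.

## 1. Introduction

Hohenberg and Kohn [HK] left open which densities are ground-state densities of some external potential. The Kohn–Sham method [KS] assumes that the density of an interacting system is also a ground-state density of a non-interacting one. These questions form the *$v$-representability problem*.

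### Previous results

- Mixtures of ground states must be allowed (Levy [Le], Lieb [Li]). Even then some densities of finite kinetic energy are not representable [EE].
- Lieb [Li] proved that the representable densities are dense. Garrigue [G1] obtained approximate representability at every excited level, by maximizing a discretized dual functional.
- Exact representability is known on lattices [CCR] and after coarse-graining [La2].
- In the continuum, general exact results are one-dimensional. Sutter, Penz, Ruggenthaler, van Leeuwen and Giesbertz [SPR] represented every positive $H^1$ density on the circle by an $H^{-1}$ potential, and Corso [C] developed this theory further. The method rests on the embedding $H^1\subset C^0$.
- Uniqueness of the potential is known under various hypotheses; see [G2, La3].

To my knowledge, it was not known whether every smooth positive density on the three-dimensional torus is representable, even without interaction.

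### Setting

Let $\Omega$ be an open subset of $\mathbb R^3$, or the torus $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. We consider $N\ge2$ fermions with $q\ge 1$ spin states and an even measurable interaction satisfying
$$0\le w(x)\le c_w(1+|x|^{-1}).\tag{1}$$
On the torus, $|x|$ is the distance to $0$. Both $w=0$ and the Coulomb interaction are allowed.

A *potential* is a real distribution $v\in W^{-1,3}_{\rm loc}(\Omega)$, that is, locally $v=\operatorname{div}\alpha$ with $\alpha\in L^3$. This class contains $L^{3/2}_{\rm loc}$. On antisymmetric $n$-particle test functions, with $\rho_\Psi$ the spin-summed density, put
$$\mathfrak q_v(\Psi)=\int|\nabla\Psi|^2+\int\sum_{i<j}w(x_i-x_j)|\Psi|^2+\langle v,\rho_\Psi\rangle .$$
Let $E_n^{(k)}(v)$, $k\ge0$, be the min–max values of this form, and $E_n=E_n^{(0)}$.

We call $v$ *admissible* if $E_N(v)>-\infty$. The form is then closable (Section 2) and defines a self-adjoint operator $H_N(v)$. This is the usual operator if $v\in L^{3/2}+L^\infty$, and the Friedrichs extension if $v\in L^2_{\rm loc}$. Closed forms are set to $+\infty$ off their domains.

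An *ensemble* is a density matrix $\Gamma=\sum_mp_m|\Psi_m\rangle\langle\Psi_m|$. Its density $\rho_\Gamma$ and energy $\mathfrak q_v(\Gamma)$ are defined by linearity. It is a *ground ensemble* if $\mathfrak q_v(\Gamma)=E_N(v)$. An admissible $v$ *represents* $\rho$ if it has a ground ensemble with density $\rho$. Lieb's functional is
$$F(\rho)=\inf\{\mathfrak q_0(\Gamma):\rho_\Gamma=\rho\}.$$

By a *positive density* we mean a function with
$$\int\rho=N,\qquad \sqrt\rho\in H^1_0(\Omega),\qquad \log\rho\in L^\infty_{\rm loc}(\Omega).$$
The last condition holds if $\rho$ is continuous and strictly positive. We write
$$\beta=\nabla\log\rho,\qquad v_B=\frac{\Delta\sqrt\rho}{\sqrt\rho}=\tfrac12\operatorname{div}\beta+\tfrac14|\beta|^2 .$$

### New results

**Theorem A.** *Let $\rho$ be a positive density on $\Omega$.*

1. *Some admissible potential represents $\rho$ if and only if $\nabla\rho\in L^3_{\rm loc}(\Omega)$.*
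2. *Up to a constant, every representing potential has the form $v=v_B-e$, where $e\ge0$ and $e\in L^p_{\rm loc}$ for all $p<\infty$. The function $e$ is continuous on any open set where $\nabla\rho\in L^r_{\rm loc}$ for some $r>3$. If $w=0$, it is smooth wherever $\rho$ is smooth.*
3. *The ground ensembles of $v$ with density $\rho$ are exactly the minimizers of $F(\rho)$. If $\Omega$ is connected, $v$ is unique up to a constant.*
4. *If $\Omega=\mathbb R^3$ and $\beta\in L^r+L^\infty$ for some $r>3$, then $e$ is bounded.*

Parts 1 and 2, with the Sobolev embedding, give the following criterion for $3/2\le p\le\infty$.

> A positive density is represented by a potential in $L^p_{\rm loc}$ if and only if $\Delta\sqrt\rho\in L^p_{\rm loc}$.

The criterion does not involve $w$, so interacting and non-interacting representability coincide. Under the hypothesis of part 4, $v$ lies in Lieb's class $L^{3/2}+L^\infty$ exactly when $v_B$ does. For example, every normalized finite sum $\sum c_ie^{-a_i|x-R_i|}$ with $a_i,c_i>0$ is representable in that class.

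**Theorem B.** *Let $w=|x|^{-1}$ and $v_{\rm ext}=-\sum_aZ_a|x-R_a|^{-1}$. Let $\rho$ be the density of a ground state of $H_N(v_{\rm ext})$ on $\mathbb R^3$. Then $\Omega=\{\rho>0\}$ is open, connected and of full measure. There is a continuous function $v_{\rm xc}$ on $\Omega$, smooth away from the nuclei and unique up to a constant, such that*
$$v_{\rm ext}+\rho*|x|^{-1}+v_{\rm xc}$$
*represents $\rho$ for non-interacting fermions on $\Omega$.*

On the torus, let $\mathcal D=\{\rho\in W^{1,3}\cap C^0:\rho>0,\ \int\rho=N\}$. This is an open subset of an affine Banach space. Let $v[\rho]$ be the representing potential, normalized by $E_N(v[\rho])=0$.

**Theorem C.** *Let $\Omega=\mathbb T^3$.*

1. *For every $k\ge0$ and $\rho\in\mathcal D$, there is a potential $v$ with an ensemble of density $\rho$ supported in $\ker(H_N(v)-E_N^{(k)}(v))$. It has the form and regularity stated in Theorem A(2).*
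2. *The map $\rho\mapsto v[\rho]$ is continuous from $\mathcal D$ to $W^{-1,3}$. The functional $F$ is continuously Fréchet differentiable on $\mathcal D$, with $dF(\rho)=-v[\rho]$.*
3. *The densities of pure ground states form a closed subset of $\mathcal D$. For $w=0$, $N=2$, $q=1$, this subset is not dense.*

In the periodic setting, part 1 makes the approximate representability of [G1] exact. Part 3 proves a version, for the topology of $\mathcal D$, of the non-density conjectured there. Part 2 contrasts with the non-differentiability of $F$ in Lieb's topology [La1].

The potential in Theorem B need not be bounded at infinity or near zeros of $\rho$. I understand that a 2026 preprint of OpenAI, cited in [CDG], gives a Coulomb ground-state density with no Kohn–Sham potential in $L^{3/2}+L^\infty$. I have not been able to consult it. Such an example is compatible with Theorem B.

### Method

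We regard a state as a Hilbert-space-valued function $U(x)$ of one particle's position. The conditional amplitude $u=U/\sqrt\rho$, familiar from quantum chemistry [LPS, BBS], takes values in a sphere. It satisfies an equation of harmonic map type whose energy density is $e$.

Such equations can have singular solutions in three dimensions. However, the model singularity $x/|x|$ would produce the potential $-2/|x|^2$, for which the Hamiltonian is unbounded below. We turn this observation into an a priori $L^2$ bound on $e$, Proposition 6, which is the core of the paper.

The idea that stability forces regularity comes from harmonic maps [SU], and in particular from its use in eigenvalue optimization by Karpukhin–Stern [KaS] and Vinokurov [V]. No result of those papers is used.

## 2. Quadratic forms

We write $\|\cdot\|$ for the $L^2$ norm. On the torus, small balls are identified with Euclidean balls. We use the IMS formula
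$$\sum_l\mathfrak q_v(J_l\Phi)=\mathfrak q_v(\Phi)+\sum_l\big\||\nabla J_l|\Phi\big\|^2\qquad\text{when }\sum_l J_l^2=1.$$

Let $K\subset\Omega$ be compact and $\delta>0$. Splitting $\alpha$ into a bounded part and a part small in $L^3$ gives
$$|\langle v,|\Xi|^2\rangle|\le\delta\|\nabla\Xi\|^2+C\|\Xi\|^2\tag{2}$$
for Hilbert-space-valued $\Xi\in H^1$ supported in $K$. In particular, compactly supported $H^1$ functions may be used in the min–max values.

**Lemma 1.** *Fix $k$ and two disjoint closed balls in $\Omega$. In each ball fix $N-1+k$ real normalized test functions $\varphi_i$ with disjoint supports. Then*
$$E_N^{(k)}(v)\le E_1(v)+(N-1)\max_\varphi\langle v,\varphi^2\rangle+C,\tag{3}$$
*where the maximum is over these functions. The constant is independent of $v$ and of the open set containing the balls.*

*Proof.* Choose smooth $J_1,J_2$ with bounded gradients and $J_1^2+J_2^2=1$, such that $J_l$ vanishes on the $l$-th ball. Given a normalized one-particle test function $\phi$, IMS provides a normalized $\phi'$ that vanishes on one ball and satisfies $\mathfrak q_v(\phi')\le\mathfrak q_v(\phi)+C$.

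With the functions in that ball, form the determinants
$$\phi'\wedge\varphi_1\wedge\dots\wedge\varphi_{N-2}\wedge\varphi_{N-1+i},\qquad 0\le i\le k.$$
They have disjoint supports. Their interaction energies are bounded because each $w*\varphi_i^2$ is bounded. Use their span in the min–max principle. ∎

**Lemma 2.** *There is $C_0=C_0(N,k,c_w)$ such that every nonzero real compactly supported $\phi\in H^1(\Omega)$ satisfies*
$$N^{-1}\|\phi\|^2E_N^{(k)}(v)\le\langle v,\phi^2\rangle+C_0\|\phi\|_{H^1}^2.\tag{4}$$

*Proof.* By homogeneity assume $\|\phi\|^2=N$. We use the Harriman–Lieb orbitals [H, Li]. Let $s$ be the marginal of $\phi^2$ in the first coordinate, and let $\vartheta'=2\pi s/N$. The functions $\phi_m=N^{-1/2}\phi e^{im\vartheta}$ are orthonormal. Since $\|s\|_\infty\le C\|\phi\|_{H^1}$, we have $\|\phi_m\|_{H^1}\le C_m\|\phi\|_{H^1}$.

The determinants $\phi_{lN+1}\wedge\dots\wedge\phi_{lN+N}$, $0\le l\le k$, differ pairwise in $N\ge2$ orbitals. Hence every unit vector in their span has density $\phi^2$. Hardy's inequality bounds the interaction, and (4) follows. ∎

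Let $v$ be admissible. By Lemma 1, $E_1(v)\ge-\Lambda$ for some $\Lambda\ge0$. Thus the one-body form
$$\mathfrak h_v(\Xi)=\|\nabla\Xi\|^2+\langle v,|\Xi|^2\rangle$$
is at least $-\Lambda\|\Xi\|^2$, also for Hilbert-space-valued $\Xi$. Since $w\ge0$, we have $E_n(v)\ge-n\Lambda$.

Let $\zeta=\sin(\frac\pi2\theta)$ with $\theta\in C_c^\infty(\Omega;[0,1])$. IMS with $\zeta$ and $\cos(\frac\pi2\theta)$, followed by (2), gives
$$\|\nabla(\zeta\Xi)\|^2\le2\mathfrak h_v(\Xi)+C\|\Xi\|^2,\qquad
\|\nabla_i(\zeta(x_i)\Phi)\|^2\le2\mathfrak q_v(\Phi)+C\|\Phi\|^2.\tag{5}$$
A form-Cauchy sequence tending to $0$ in $L^2$ therefore tends to $0$ in $H^1_{\rm loc}$, so its pairing with every test function tends to $0$. This proves that the forms are closable. Estimate (5) extends to the closures.

**Cutoffs.** Let $\rho$ be a positive density. There are $\theta_n\in C_c^\infty(\Omega;[0,1])$, eventually equal to $1$ on each compact set, with $\int\rho|\nabla\theta_n|^2\to0$.

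To see this, take real test functions $\phi_n\to\sqrt\rho$ in $H^1$ and almost everywhere. Put $t_n=\min(1,\phi_n^+/\sqrt\rho)$. Then
$$\sqrt\rho\,|\nabla t_n|\le|\nabla(\phi_n-\sqrt\rho)|+(1-t_n)|\nabla\sqrt\rho|\to0\quad\text{in }L^2 .$$
Mollify $t_n$, replace it by $\zeta+(1-\zeta)t_n$ with $\zeta=1$ on a given compact set, and take a diagonal sequence. On the torus take $\theta_n=1$. We set
$$\chi_n=\sin(\tfrac\pi2\theta_n),\qquad X_n=\prod_{i=1}^N\chi_n(x_i).$$

To an ensemble $\Gamma$ we associate the function
$$U(x)=\big(\sqrt{Np_m}\,\Psi_m(x,\cdot)\big)_m\in\mathcal K:=\ell^2\otimes\mathbb C^q\otimes\textstyle\bigwedge^{N-1}L^2(\Omega;\mathbb C^q).$$
We write $|\cdot|$ for the norm of $\mathcal K$ and $(\cdot,\cdot)$ for the real part of its inner product. Thus $|U|^2=\rho_\Gamma$.

**Lemma 3.** *Let $v$ be admissible and $\rho$ a positive density. Then $\ell=\lim_n\langle v,\chi_n^2\rho\rangle$ exists in $(-\infty,+\infty]$, and*
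$$\mathfrak q_v(\Gamma)=\mathfrak q_0(\Gamma)+\ell\qquad\text{whenever }\rho_\Gamma=\rho.\tag{6}$$

*Proof.* If $|\Xi|^2\le C\rho$, IMS gives
$$\mathfrak h_v(\chi_n\Xi)\le\mathfrak h_v(\Xi)+C\int\rho\,\big(1-\chi_n^2+|\nabla\theta_n|^2\big).$$
With lower semicontinuity, this shows $\mathfrak h_v(\Xi)=\lim\mathfrak h_v(\chi_n\Xi)$.

If $|\Xi|^2=\rho$, then $\mathfrak h_v(\chi_n\Xi)=\mathfrak h_0(\chi_n\Xi)+\langle v,\chi_n^2\rho\rangle$. By (5), both sides are infinite when $\chi_n\Xi\notin H^1$. Taking $\Xi=\sqrt\rho$ shows that $\ell$ exists. Taking $\Xi=U$ gives $\mathfrak h_v(U)=\mathfrak h_0(U)+\ell$.

It remains to check that, when $\rho_\Psi\le C\rho$,
$$\mathfrak q_v(\Psi)=N\mathfrak h_v(\Psi)+\int\sum_{i<j}w(x_i-x_j)|\Psi|^2,$$
where $\mathfrak h_v$ acts in the first variable. The right side is a closed form extending $\mathfrak q_v$. If it is finite at $\Psi$, then the functions $X_n\Psi$ are compactly supported and in $H^1$. Their energies are bounded, because $\chi_n(x_2)\cdots\chi_n(x_N)$ is a contraction commuting with the one-body operator in $x_1$. Since $X_n\Psi\to\Psi$ in $L^2$, the function $\Psi$ belongs to the domain of $\mathfrak q_v$. ∎

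## 3. The equation for the conditional amplitude

In this section $v$ is admissible, $E_1(v)\ge-\Lambda$, and $\Gamma$ is supported in $\ker H_N(v)$. Any eigenvalue can be moved to $0$ by adding a constant to $v$.

Put $\lambda=(N-1)\Lambda+1$ and define operators on $\mathcal K$ by
$$A=H_{N-1}(v)+\lambda\ge1,\qquad W(x)=\sum_{j\ge2}w(x-x_j)\ge0 .$$
The essential point is that $A$ does not depend on $x$. For $\mathcal K$-valued functions put
$$T=-\Delta+A,\qquad D\Xi=(\nabla\Xi,A^{1/2}\Xi),\qquad \mathcal V=\{\Xi\in L^2:D\Xi\in L^2\}.$$
Weak equations are tested against compactly supported elements of $\mathcal V$.

Hardy's inequality in $x$ gives
$$\|W\Xi\|\le C(N,c_w)\|\nabla\Xi\|\qquad\text{if $\Xi$ is supported in a ball of radius }1.\tag{7}$$
Hardy's inequality in $x_j$, together with (5), gives
$$|W(x)\Phi|\le C|A^{1/2}\Phi|,\qquad\text{locally uniformly in }x\in\Omega.\tag{8}$$
Moreover $x\mapsto W(x)\Phi$ is continuous for $\Phi\in\operatorname{Dom}A^{1/2}$. This holds for test functions because $w\in L^2_{\rm loc}$, and it extends by (8).

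We have $U\in\mathcal V_{\rm loc}$ and, weakly,
$$TU+(v-\lambda)U+WU=0.\tag{9}$$
Indeed, on test functions $\mathfrak q_v$ is the sum of three forms bounded below: the one-body form in $x$, the $(N-1)$-body form, and $W$. By (5), form convergence therefore implies convergence in $\mathcal V_{\rm loc}$. Testing the eigenvalue equation against antisymmetrized products $g(x)\Phi$ of test functions gives (9) for those products. The general case follows by density.

Now let $\rho$ be any function on an open set $O\subset\Omega$ with $\log\rho\in L^\infty_{\rm loc}$ and $\beta\in L^3_{\rm loc}$. It need not be the density of $\Gamma$. Multiplication by any power of $\rho$ preserves $H^1_{\rm loc}$. For compactly supported $\xi\in H^1$, expanding the gradient gives
$$\|\nabla(\sqrt\rho\,\xi)\|^2+\langle v_B,\rho|\xi|^2\rangle=\int\rho|\nabla\xi|^2.\tag{10}$$
Define
$$u=U/\sqrt\rho,\qquad e=v_B-v+\lambda .$$
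By (10), equation (9) and the bound $E_1(v)\ge-\Lambda$ become
$$Tu-eu=\beta\cdot\nabla u-Wu,\tag{11}$$
$$\langle e,\rho\phi^2\rangle\le\int\rho\,\big(|\nabla\phi|^2+(\lambda+\Lambda)\phi^2\big),\qquad\phi\in C_c^\infty(O).\tag{12}$$

### Linear regularity

On $L^2(\mathbb R^3;\mathcal K)$, the Fourier transform and the spectral theorem give
$$\|TV\|^2=\|\Delta V\|^2+2\|A^{1/2}\nabla V\|^2+\|AV\|^2.\tag{13}$$
They also show that $DT^{-1}$ maps $H^m$ to $H^{m+1}$.

The kernel of $T^{-1}$ is $\exp(-|x|\sqrt A)/(4\pi|x|)$. Hence the kernel of $DT^{-1}$ has operator norm at most $C|x|^{-2}\exp(-|x|/2)$. It follows that $DT^{-1}$ maps

- $L^p$ to $L^r$ if $1<p<3$ and $1/r=1/p-1/3$, by the Hardy–Littlewood–Sobolev inequality;
- $L^p$ to bounded continuous functions if $3<p<\infty$.

Finally, $DT^{-1}\operatorname{div}$ is bounded on $L^r$ for $1<r<\infty$. This follows from Mikhlin's theorem for Hilbert-space-valued functions [BL, Theorem 6.1.6], since the derivatives of order $m$ of its symbol have operator norm at most $C_m|\xi|^{-m}$.

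**Lemma 4.** *Let $u\in\mathcal V_{\rm loc}$ solve $Tu=\mathsf a\,Du+f+\operatorname{div}G$, where $\mathsf a(x):\mathcal K^4\to\mathcal K$ is linear with operator norm in $L^3_{\rm loc}$. Let $2\le r<\infty$ and $1/p=1/r+1/3$. If $f\in L^p_{\rm loc}$ and $G\in L^r_{\rm loc}$, then $Du\in L^r_{\rm loc}$.*

*Proof.* Let $\eta$ be a cutoff supported in a small ball $B$, and $V=\eta u$. Then $TV=1_B\mathsf a\,DV+f'+\operatorname{div}(\eta G)$, where
$$f'=\eta f-\nabla\eta\cdot G-2\nabla\eta\cdot\nabla u-(\Delta\eta)u-\mathsf a(\nabla\eta\otimes u,0).$$
Suppose first that $r\le6$. Then $f'\in L^p\cap L^{6/5}$, since $u\in L^6_{\rm loc}$. Thus $DV=S\,DV+Y_0$, with $S=DT^{-1}1_B\mathsf a$ and $Y_0\in L^2\cap L^r$.

On both $L^2$ and $L^r$, the norm of $S$ is at most $C_r\|\mathsf a\|_{L^3(B)}$. This is at most $1/2$ if $B$ is small. Hence $DV=\sum_{n\ge0} S^nY_0\in L^r$.

If $r>6$, the case $r=6$ gives $Du\in L^6_{\rm loc}$ and $u\in L^\infty_{\rm loc}$. Then again $f'\in L^p$, and the same argument applies. ∎

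Taking $r=6$ in (11) shows the following: *if $e$ is a function and $eu\in L^2_{\rm loc}$, then $\eta u\in\operatorname{Dom}T$ for every cutoff $\eta$.* Indeed $Du\in L^6_{\rm loc}$, so $\beta\cdot\nabla u\in L^2_{\rm loc}$.

**Proposition 5.** *Let $\rho=\rho_\Gamma$, and suppose only that $\log\rho\in L^\infty_{\rm loc}(O)$. Then $\nabla\rho\in L^3_{\rm loc}(O)$, the map $u$ is continuous, and*
$$e=|Du|^2+(u,Wu).\tag{14}$$
*Moreover $e$ has on $O$ all the regularity stated in Theorem A(2).*

*Proof.* Locally $v-\lambda=\operatorname{div}\alpha$ with $\alpha\in L^3$, so (9) reads
$$TU=\alpha\cdot\nabla U-WU-\operatorname{div}(\alpha U).$$
Since $U$ is locally bounded, Lemma 4 gives $DU\in L^3_{\rm loc}$. Hence $\nabla\rho$ and $Du$ are in $L^3_{\rm loc}$, and (11) holds.

Test (11) with $gu$, where $g$ is a real test function. Since $|u|=1$ and $(u,\nabla u)=0$, we obtain (14).

By (8) and $|Du|\ge1$, equations (11) and (14) give
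$$|Tu|\le(|\beta|+C|Du|)\,|Du|.$$
So $Tu=\mathsf a\,Du$ for a rank-one coefficient $\mathsf a$ with norm in $L^3_{\rm loc}$. Lemma 4 gives $Du\in L^p_{\rm loc}$ for all $p<\infty$. The same then holds for $e$, and $u$ is continuous.

If $\beta\in L^r_{\rm loc}$ with $r>3$, then $T(\eta u)\in L^p$ for some $p>3$, so $Du$ is continuous. By (8) and the sentence following it, $Wu$ is continuous. Hence $e$ is continuous.

If $w=0$ and $\rho$ is smooth, then $Tu=|Du|^2u+\beta\cdot\nabla u$. Since $H^m\cap L^\infty$ is an algebra, $Du\in H^m_{\rm loc}\cap L^\infty_{\rm loc}$ implies $Du\in H^{m+1}_{\rm loc}$. Smoothness follows by induction. ∎

## 4. The a priori estimate

We need a bound on $e$ that applies before the constraint $|u|=1$ has been achieved. Condition (C) below replaces that constraint. Write $B_r=\{|x|<r\}$.

**Proposition 6.** *For every $L\ge1$ there are $\varepsilon,C>0$ with the following property. Let $A\ge0$ be self-adjoint on $\mathcal K$. On $B_4$, suppose that*
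$$L^{-1}\le\rho\le L,\qquad\|\beta\|_{L^3}\le\varepsilon,\qquad\|u\|_{L^2}\le L,\qquad e\in L^2(B_4;\mathbb R),$$
*that $\eta u\in\operatorname{Dom}T$ for all $\eta\in C_c^\infty(B_4)$, and that*
$$Tu-eu=\beta\cdot\nabla u-f .$$
*Assume the following, for all real $g\in C_c^\infty(B_4)$.*

- **(S)** $\int\rho eg^2\le\int\rho(|\nabla g|^2+Lg^2)$.
- **(R)** $(u,f)\ge0$ *a.e., and* $\|gf\|\le L\|\nabla(gu)\|$.
- **(C)** *There are constants $a\le b$, with $a\le L$ and $b\ge-L$, such that $e=a$ a.e. on $\{|u|>1\}$ and $e=b$ a.e. on $\{|u|<1\}$.*

*Then $\|e\|_{L^2(B_1)}\le C$.*

*Proof.* Assume $\varepsilon\le1/2$. Constants $C$ in this proof depend only on $L$, and not on $\varepsilon$. Put $\sigma=|u|^2$ and $z=\sigma-1$. Both belong to $H^2_{\rm loc}$.

**Step 1: consequences of (C).** For real $\psi\in C_c^\infty(B_4)$,
$$ez\le L|z|,\qquad\int e\,\partial_i(\psi z)=0,\qquad\int e\,\Delta(\psi z)\ge0\ \text{ if }\psi\ge0.\tag{15}$$
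The first statement is immediate. The second follows from $e\,\partial_i(\psi z)=\partial_i\big(\psi(az_+-bz_-)\big)$, which holds because $\nabla z=0$ a.e. on $\{z=0\}$.

For the third, let $y=\psi z$. We have $\Delta y=0$ a.e. on $\{y=0\}$ and $\int\Delta y=0$. Therefore
$$\int e\Delta y=(a-b)\int_{\{y>0\}}\Delta y .$$
The last integral equals $\lim_n\int\min(1,ny_+)\Delta y$, which is nonpositive by integration by parts.

**Step 2: $u$ is bounded.** The equation gives
$$\tfrac12\operatorname{div}(\rho\nabla\sigma)=\rho\big(|Du|^2-e\sigma+(u,f)\big).$$
On $\{\sigma>1\}$ the right side is at least $-L\rho\sigma$. Hence $y=\max(\sigma,1)$ satisfies $-\operatorname{div}(\rho\nabla y)\le2L\rho y$ weakly. The De Giorgi–Moser estimate for subsolutions [HL, Theorem 4.1] gives $\sup_{B_3}y\le C\|y\|_{L^1(B_4)}$. Thus $|u|\le C$ on $B_3$.

**Step 3: energy bounds.** For real $g\in C_c^\infty(B_3)$, test the equation with $\rho g^2u$. Using (R), then (15), then (S), we get
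$$\int\rho|D(gu)|^2-C\|\nabla g\|^2\le\int\rho eg^2\sigma\le\int\rho eg^2+C\|g\|^2\le C\|g\|_{H^1}^2 .$$
This bounds each of the three integrals in absolute value. The bounds extend to $g\in H_0^1(B_3)$. Since $\|g/\sqrt\rho\|_{H^1}\le C\|g\|_{H^1}$, we may remove the weights:
$$\|D(gu)\|^2+\Big|\int eg^2\sigma\Big|+\Big|\int eg^2\Big|\le C\|g\|_{H^1}^2.\tag{16}$$
In particular $\|\nabla u\|_{L^2(B_2)}+\|f\|_{L^2(B_2)}\le C$.

**Step 4: a nonnegative form.** For $\Xi,\Theta\in\mathcal V$ with compact support in $B_4$, put
$$Q(\Xi,\Theta)=\int(D\Xi,D\Theta)-\int e\,(\Xi,\Theta),$$
$$Q_+(\Xi,\Theta)=Q(\Xi,\Theta)+2\varepsilon\int(\nabla\Xi,\nabla\Theta)+L\int(\Xi,\Theta).$$
Sobolev's inequality $\|g\|_6\le\|\nabla g\|$ gives $\|\beta g\|\le\varepsilon\|\nabla g\|$. Applying (S) to $g/\sqrt\rho$, by density, yields
$$\int eg^2\le\|\nabla g-\tfrac12\beta g\|^2+L\|g\|^2\le(1+2\varepsilon)\|\nabla g\|^2+L\|g\|^2 .$$
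Summing over coordinates in $\mathcal K$ shows that $Q_+$ is nonnegative. By (16), $Q_+(gu,gu)\le C\|g\|_{H^1}^2$ for $g\in C_c^\infty(B_3)$.

**Step 5: derivatives of $u$ are almost null vectors of $Q_+$.** Let $1\le r<s\le2$, and put
$$M=(s-r)^{-2},\qquad Y(s)=\|e\|_{L^2(B_s)}.$$
Choose $\eta\in C_c^\infty(B_s;[0,1])$ equal to $1$ on $B_r$, with $|\nabla\eta|^2+|\nabla^2\eta|\le CM$. Then $V=\eta u$ satisfies $TV-eV=P$, where
$$P=\beta\cdot\nabla V-\eta f-2\nabla\eta\cdot\nabla u-(\Delta\eta+\beta\cdot\nabla\eta)u .$$
Let $Z=\|\Delta V\|=\|\nabla^2V\|$. Steps 2 and 3 give the first of the bounds
$$\|P\|\le\varepsilon Z+CM,\qquad Z\le C\,(Y(s)+M).\tag{17}$$
The second follows from the first, since (13) gives $Z\le\|TV\|\le CY(s)+\|P\|$.

By (13), $\partial_iV\in\mathcal V$, and $\int(D\partial_iV,D\Xi)=-\int(TV,\partial_i\Xi)$. Hence
$$Q(\partial_iV,\Xi)=-\int e\,\partial_i(V,\Xi)-\int(P,\partial_i\Xi).\tag{18}$$
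No derivative of $e$ occurs here. Take $\Xi=\partial_iV$, sum over $i$, and use (15) with $\psi=\eta^2$:
$$\sum_iQ(\partial_iV,\partial_iV)=-\tfrac12\int e\,\Delta(\eta^2\sigma)-\int(P,\Delta V)\le-\tfrac12\int e\,\Delta(\eta^2)+\|P\|Z .$$
With (17), this gives
$$\begin{aligned}\sum_iQ_+(\partial_iV,\partial_iV)&\le 3\varepsilon Z^2+CM\,(Y(s)+Z+M)\\&\le C\big(\varepsilon Y(s)^2+\varepsilon^{-1}M^2\big).\end{aligned}\tag{19}$$

**Step 6: recovering $e$.** Take $\Xi=gu$ in (18), with real $g\in C_c^\infty(B_r)$. Then $(V,\Xi)=g+gz$, so (15) gives
$$\int e\,\partial_ig=-Q(\partial_iV,gu)-\int(P,\partial_i(gu)).$$
Replacing $Q$ by $Q_+$ costs at most $C(\varepsilon Z+M)\|g\|_{H^1}$. Apply the Cauchy–Schwarz inequality for $Q_+$, and use (16), (17) and (19):
$$\Big|\int e\,\partial_ig\Big|\le C\big(\varepsilon^{1/2}Y(s)+\varepsilon^{-1/2}M\big)\|g\|_{H^1}.$$

Let $\bar e$ be the mean of $e$ over $B_r$. By Bogovskii's theorem [Ga, Theorem III.3.1], $e-\bar e$ is the divergence of a field in $H_0^1(B_r)$ of norm at most $C\|e-\bar e\|_{L^2(B_r)}$. The constant is uniform for $1\le r\le 2$ by scaling. Testing with this field gives
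$$\|e-\bar e\|_{L^2(B_r)}\le C\big(\varepsilon^{1/2}Y(s)+\varepsilon^{-1/2}M\big).$$
The last term of (16), for one fixed nonzero $g$ supported in $B_1$, gives $|\bar e|\le C+C\|e-\bar e\|_{L^2(B_r)}$. Therefore
$$Y(r)\le C_1\big(\varepsilon^{1/2}Y(s)+\varepsilon^{-1/2}(s-r)^{-2}\big),\qquad C_1=C_1(L).$$

Fix $\varepsilon$ with $C_1\varepsilon^{1/2}\le1/8$, and let $r_n=2-2^{-n}$. Then $Y(r_n)\le\frac18Y(r_{n+1})+C4^n$. Since $Y(2)<\infty$, iteration gives $Y(1)\le C$. ∎

**Corollary 7.** *In the setting of (11)–(12), let $B=B(x_0,4R)\Subset O$ with $4R\le1$. Suppose that on $B$:*

- *$e$ and $eu$ are square integrable;*
- *the mean of $|u|^2$ is at most $2$;*
- *the oscillation of $\log\rho$ is at most $L_0$;*
- *(C) holds with $L_0$ in place of $L$.*

*There are $\varepsilon,C>0$, depending only on $L_0,\Lambda,N,c_w$, such that $\|\beta\|_{L^3(B)}\le\varepsilon$ implies*
$$\|e\|_{L^2(B(x_0,R))}\le CR^{-1/2}.$$

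*Proof.* Rescale $B$ to $B_4$, multiplying $A$, $e$ and $f=Wu$ by $R^2$. The $L^3$ norm of $\beta$ is unchanged. Multiply the weight $\rho$ by a constant to normalize it, keeping $u$ fixed. Condition (S) follows from (12), and (R) from $W\ge0$ and (7). The domain condition was noted after Lemma 4. Proposition 6 applies with $L$ independent of $R$. ∎

If $|u|=1$, condition (C) holds trivially with $a=b=0$.

## 5. Construction of the potential

Let $\rho$ be a positive density with $\nabla\rho\in L^3_{\rm loc}$, and fix $k\ge0$. Put $\rho_j=c_j\chi_j^2\rho$, with $c_j$ chosen so that $\int\rho_j=N$. Then $c_j\to1$ and $\sqrt{\rho_j}\to\sqrt\rho$ in $H^1$. Choose increasing open sets with $\operatorname{supp}\chi_j\subset\Omega_j\Subset\Omega$. On the torus, $\Omega_j=\mathbb T^3$ and $\rho_j=\rho$. At stage $j$ all operators act on $\Omega_j$.

**Step 1: a truncated dual problem.** As in [Li, G1], we maximize the dual functional, but we regularize it by a pointwise bound. For real $y\in L^\infty(\Omega_j)$ let
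$$G_j(y)=E_N^{(k)}(v_B+y)-\int y\rho_j .$$
By (2), $H_N(v_B+y)$ has compact resolvent. By (10), the numbers
$$\langle v_B,\rho_j\rangle=c_j\int\rho|\nabla\chi_j|^2-\|\nabla\sqrt{\rho_j}\|^2$$
are bounded. Lemma 2 therefore gives $G_j\le C$, uniformly in $j$.

By the min–max formula, $G_j$ is an infimum of weak-$*$ continuous functions. It thus has a maximizer $y_j$ on the ball $\|y\|_\infty\le j$.

Let $\mathcal S$ be the set of ensembles in the eigenspace of $E_N^{(k)}(v_B+y_j)$. This is a finite-dimensional compact convex set. By first-order degenerate perturbation theory, the right derivative of $G_j$ at $y_j$ in the direction $y-y_j$ is at least
$$\min_{\Gamma\in\mathcal S}\int(y-y_j)(\rho_\Gamma-\rho_j).$$
This minimum is therefore nonpositive for every $y$ in the ball. The minimax theorem provides a single $\Gamma_j\in\mathcal S$, with density $\sigma_j$, such that $\int(y-y_j)(\sigma_j-\rho_j)\le0$ for all such $y$. Equivalently, almost everywhere,
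$$y_j=j\ \text{ on }\{\sigma_j>\rho_j\},\qquad y_j=-j\ \text{ on }\{\sigma_j<\rho_j\}.\tag{20}$$
Since $\mathfrak q_{v_B}\ge0$ by (10),
$$C\ge G_j(y_j)=\mathfrak q_{v_B}(\Gamma_j)+j\|\sigma_j-\rho_j\|_{L^1}\ge j\|\sigma_j-\rho_j\|_{L^1}.$$
Hence $\sigma_j\to\rho$ in $L^1$.

**Step 2: a uniform lower bound.** Put $v_j=v_B+y_j-\kappa_j$, with the constant $\kappa_j$ chosen so that $E_N^{(k)}(v_j)=0$. Then
$$\langle v_j,\rho_j\rangle=\langle v_B,\rho_j\rangle-G_j(y_j)\le C.$$
Lemma 2 gives $\langle v_j,\phi^2\rangle\ge-C_0\|\phi\|_{H^1}^2$.

Fix a real test function $\varphi$. Choose $t>0$ with $t\varphi^2\le\rho_j/2$ for large $j$. The functions $\psi_j=(\rho_j-t\varphi^2)^{1/2}$ are bounded in $H^1$, and
$$t\langle v_j,\varphi^2\rangle=\langle v_j,\rho_j\rangle-\langle v_j,\psi_j^2\rangle\le C.$$
Thus
$$|\langle v_j,\varphi^2\rangle|\le C_\varphi.\tag{21}$$
Lemma 1 now gives $E_1(v_j)\ge-\Lambda$, with $\Lambda$ independent of $j$.

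**Step 3: compactness of the potentials.** Apply Section 3 to $v_j$ and $\Gamma_j$, with reference function $c_j\rho$. We obtain
$$u_j=U_j/\sqrt{c_j\rho},\qquad e_j=\lambda+\kappa_j-y_j\in L^\infty(\Omega_j).$$
On any fixed compact set, $\rho_j=c_j\rho$ for large $j$. There (20) gives the two equalities in (C), with $a_j=\lambda+\kappa_j-j$ and $b_j=\lambda+\kappa_j+j$.

For a fixed normalized $\varphi$ we have $a_j\le\int e_j\varphi^2\le b_j$. By (21), $a_j\le C$ and $b_j\ge-C$. Also $|u_j|^2\to1$ in $L^1_{\rm loc}$.

Given $x_0\in\Omega$, fix $L_0$ valid on a neighbourhood of $x_0$. Then choose $R$ so small that $\|\beta\|_{L^3(B(x_0,4R))}\le\varepsilon$. Corollary 7 applies for all large $j$. Hence $e_j$ is bounded in $L^2_{\rm loc}(\Omega)$. Along a subsequence,
$$e_j\rightharpoonup e\ \text{ in }L^2_{\rm loc}(\Omega),\qquad\text{and we set } v=v_B+\lambda-e.\tag{22}$$

**Step 4: the limit, for $k=0$.** We have $\mathfrak q_{v_j}\ge0$. By (22), $\mathfrak q_v\ge0$ on test functions, so $v$ is admissible.

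Since $H_N(v_j)\Gamma_j=0$,
$$\mathfrak q_{v_j}(X_n\Gamma_jX_n)=\operatorname{Tr}\big(|\nabla X_n|^2\Gamma_j\big)\le\int|\nabla\chi_n|^2\sigma_j\tag{23}$$
for fixed $n$ and large $j$. By Step 3, estimate (2) holds for $v_j$ uniformly on $\operatorname{supp}\chi_n$. So the operators $X_n\Gamma_jX_n$ have bounded kinetic energy and fixed compact support. By Rellich's theorem they are precompact in trace norm. Moreover,
$$\|\Gamma_j-X_n\Gamma_jX_n\|_{\rm tr}^2\le4\int(1-\chi_n^2)\sigma_j .$$
Since $\sigma_j\to\rho$ in $L^1$, a subsequence of $\Gamma_j$ converges in trace norm to an ensemble $\Gamma$ with density $\rho$.

For fixed $n$, the densities of $X_n\Gamma_jX_n$ converge in $L^1$ and are bounded in $L^3$. They therefore converge in $L^2$. By (22), replacing $v_j$ by $v$ on the left of (23) makes an error that tends to $0$. Lower semicontinuity now gives
$$0\le\mathfrak q_v(\Gamma)\le\liminf_n\,\liminf_j\,\mathfrak q_v(X_n\Gamma_jX_n)\le\liminf_n\int|\nabla\chi_n|^2\rho=0 .$$
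Thus $\Gamma$ is a ground ensemble, and $v$ represents $\rho$.

## 6. Proofs of the theorems

### Theorem A

Section 5 proves existence in part 1. Proposition 5 proves necessity, and also part 2.

**Part 3.** If $v$ represents $\rho$, then $\ell$ in (6) is finite. The first assertion follows at once from (6).

Suppose that $v_1$ and $v_2$ both represent $\rho$, with ground-state energies normalized to $0$. By the first assertion they share a ground ensemble of density $\rho$. By part 2, $\delta=v_1-v_2$ is a function in $L^2_{\rm loc}$. Subtracting the eigenvalue equations gives $\sum_i\delta(x_i)\Psi_m=0$ for every $m$.

Hence, for almost every $x$, the unit vector $u(x)$ is an eigenvector of the self-adjoint multiplication operator $\sum_{j\ge2}\delta(x_j)$, with eigenvalue $-\delta(x)$. Eigenvectors with different eigenvalues are orthogonal, and $u$ is continuous. So $\delta$ is locally constant, and it is constant if $\Omega$ is connected.

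**Part 4.** We may assume $r<\infty$. Morrey's inequality bounds the oscillation of $\log\rho$ on unit balls. Also $\|\beta\|_{L^3(B(x_0,4R))}\le CR^{1-3/r}$, uniformly in $x_0$. Corollary 7, with $|u|=1$, gives
$$\sup_{x_0}\|e\|_{L^2(B(x_0,1))}<\infty .$$
Consequently the constants in (2), (5) and (8) are uniform over unit balls.

By (14), $|Du|^2\le e$. So the coefficient $|\beta|+C|Du|$ in the proof of Proposition 5 is bounded in $L^{\min(r,4)}$ on unit balls. This exponent exceeds $3$, so the radii and constants in Lemma 4 can be chosen independently of $x_0$. The proof of continuity in Proposition 5 then bounds $Du$ uniformly on $\mathbb R^3$. By (8) and (14), $e$ is bounded. ∎

### Theorem B

The ground state $\Psi$ belongs to $H^2(\mathbb R^{3N})$, so $U\in H^2(\mathbb R^3;\mathcal K)$. Hence $\rho$ is continuous and tends to $0$ at infinity, $\sqrt\rho\in H^1$, and $\nabla\rho\in L^6$. The functions $(\sqrt\rho-1/n)_+$ show that $\sqrt\rho\in H_0^1(\Omega)$. Thus $\rho$ is a positive density on $\Omega$.

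The density of a Coulomb eigenfunction is real analytic away from the nuclei [FHHS]. Therefore $\Omega$ has full measure.

Suppose $\Omega$ were the disjoint union of nonempty open sets $\Omega'$ and $\Omega''$. Since $X_n\Psi\to\Psi$ in $H^1$, we have $\Psi\in H_0^1(\Omega^N)$. Split $\Psi$ according to the number of particles in $\Omega'$. The pieces are antisymmetric $H^1$ functions, and their energies and squared norms add. Each nonzero piece is therefore a ground state vanishing on a nonempty open set. This is impossible, because eigenfunctions are real analytic on the connected complement of the collision set. So $\Omega$ is connected.

Theorem A with $w=0$ gives a representing potential $v_s=v_B-e_s$ on $\Omega$, unique up to a constant. Here $e_s$ is continuous, and $v_s$ is smooth away from the nuclei. Proposition 5, applied to $\Psi$ with $O=\{\rho>0\}$, shows that $v_B-v_{\rm ext}$ is also continuous on $\Omega$. Finally, $\rho*|x|^{-1}$ is continuous, and smooth away from the nuclei. Hence
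$$v_{\rm xc}=v_s-v_{\rm ext}-\rho*|x|^{-1}$$
has the stated properties. ∎

### Theorem C

On the torus, $|\langle v,\rho_\Psi\rangle|\le C\|v\|_{W^{-1,3}}\|\Psi\|_{H^1}^2$. So $v_j\to v$ in $W^{-1,3}$ implies norm convergence of the compact resolvents. In that case the eigenvalues converge. Moreover, ensembles in the $k$-th eigenspaces have a subsequence converging in trace norm to an ensemble in the $k$-th eigenspace of $v$. We also use that the embedding $L^2\subset W^{-1,3}$ is compact.

**Part 1.** Steps 1–3 of Section 5 hold for every $k$. They give $v_j\to v$ in $W^{-1,3}$ and $\sigma_j\to\rho$ in $L^1$. The preceding paragraph provides the ensemble, and Proposition 5 gives the regularity.

**Part 2.** Let $\rho_n\to\rho$ in $\mathcal D$, and $v_n=v[\rho_n]$. Since $\langle v_n,\rho_n\rangle=-F(\rho_n)\le0$, the argument of Step 2 in Section 5 gives a common $\Lambda$.

We have $\beta_n\to\beta$ in $L^3$. Hence $v_{B,n}\to v_B$ in $W^{-1,3}$, and Corollary 7 applies with a common radius. So $e_n$ is bounded in $L^2$, and $v_n$ is precompact in $W^{-1,3}$. Every limit point represents $\rho$ with energy $0$, and equals $v[\rho]$ by uniqueness. This proves continuity.

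The variational principle gives
$$-\langle v[\rho],\rho'-\rho\rangle\le F(\rho')-F(\rho)\le-\langle v[\rho'],\rho'-\rho\rangle .$$
With continuity of $v[\cdot]$, this proves that $F$ is $C^1$ with derivative $-v[\rho]$.

**Part 3.** Closedness follows from part 2 and the compactness above, since a trace-norm limit of pure states is pure.

Take $w=0$, $N=2$, $q=1$ and $v=0$. The ground states are $1\wedge\phi$, with $\phi$ in the span of the six functions $\cos x^i$, $\sin x^i$. Products of these six functions span a real space of dimension $19$. The ground-ensemble densities therefore form an $18$-dimensional convex subset of $\mathcal D$.

The pure-state densities among them are a smooth image of $\mathbb{CP}^5$, which has real dimension $10$. So some ground-ensemble density of $v=0$ is not the density of a pure ground state of $v=0$. By uniqueness of the potential, it is not the density of any pure ground state. A closed proper subset of $\mathcal D$ is not dense. ∎
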